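\documentclass[a4paper,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Set-up}
\numberwithin{equation}{section}

\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}

\title{The degree of irrationality of $K3$ surfaces of arbitrary Picard rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
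\keywords{Degree of irrationality, $K3$ surfaces, Galois closure, Hodge index theorem}
\subjclass[2020]{14E05, 14J28}

\begin{abstract}
Let $\mu(S)$ be the least degree of a quasi-polarization on a complex projective $K3$ surface $S$. With no assumption on the Picard lattice, we prove that the degree of irrationality of $S$ lies between $c\,\mu(S)^{1/4}$ and $(\frac12+o(1))\mu(S)^{1/2}$. It follows that the degree of irrationality is bounded on $K3$ surfaces of Picard rank $\rho$ if and only if $\rho\ge12$. We also compute the polarized degree of irrationality of certain elliptic $K3$ surfaces: in genus $g$ it takes every integer value between $2$ and $g^{1/3}/10$.
\end{abstract}

\maketitle

\section*{Introduction}

The \emph{degree of irrationality} $\irr(S)$ of a complex projective surface $S$ is the least degree of a dominant rational map $S\dashrightarrow\PP^2$. Given an ample line bundle $L$, one may allow only the maps $\varphi_V$ defined by nets $V\subset H^0(L)$ without fixed components. The resulting minimum is Moretti's \emph{polarized degree of irrationality} $\irr_L(S)$.

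Let $(S,L)$ be a $K3$ surface of Picard rank one and genus $g=2+2n(n+1)+k$. Improving on Stapleton \cite{St}, Moretti \cite[Theorem~A]{Mo} proved that
\[
\irr_L(S)\le 2+n+\lceil k/2\rceil-\lfloor k/4\rfloor ,
\]
and he computed $\irr_L(S)$ for very general $S$ of genus $3\le g\le6$. Further low genera are treated in \cite{MR}. By specialization, the same number bounds $\irr(S)$ for every $K3$ surface of genus $g$. A surface of higher Picard rank has many polarizations, so what is really being compared with $\irr(S)$ is
\[
\mu(S)=\min\bigl\{D^2\ \big|\ D\in\Pic(S),\ D^2>0\bigr\}.
\]
Up to sign and reflections in $(-2)$-curves every such $D$ is nef, so $\mu(S)$ is the least degree of a quasi-polarization.

It is natural to ask for a converse: must a $K3$ surface with a map of low degree to the plane carry a quasi-polarization of low degree? For maps of degree $2$ this is classical, and precise lattice criteria are given in \cite{BCCD}. For very general $K3$ surfaces, it is conjectured in \cite[Conjecture~4.2]{BDELU} that $\irr(S)$ is unbounded, and in \cite{St} that it has order $\sqrt g$. For abelian surfaces the answer is negative, since their degree of irrationality is at most $4$. We refer to \cite{CM} for a survey. Our main result is that the converse holds for all $K3$ surfaces.

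\begin{thmIntr}\label{main}
There is an absolute constant $c>0$ such that every complex projective $K3$ surface $S$ satisfies
\[
c\,\mu(S)^{1/4}\ \le\ \irr(S)\ \le\ \tfrac12\,\mu(S)^{1/2}+2\,\mu(S)^{1/4}+4 .
\]
If the Picard rank of $S$ is not $2$ or $3$, one can take $c=1/300$.
\end{thmIntr}

Thus a set of $K3$ surfaces has bounded degree of irrationality if and only if its members carry quasi-polarizations of bounded degree. This includes the prediction of \cite{BDELU}, and it decides the same question for every Picard lattice. In particular there is a sharp threshold for the Picard rank.

\begin{corIntr}\label{rank}
The degree of irrationality is bounded on the set of projective $K3$ surfaces of Picard rank $\rho$ if and only if $\rho\ge12$.
\end{corIntr}

The substance of Theorem~\ref{main} is the lower bound. We do not reach the exponent $1/2$, so Stapleton's conjecture remains open. The upper bound comes from running Moretti's construction with several multiple points. An optimization of that construction by Oyanedel is reported in \cite{Mo}, and we claim no novelty for this part.

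For the polarized invariant our method also gives exact values, and these go beyond the exponent $1/4$.

\begin{thmIntr}\label{exact}
Let $(S,L)$ be a polarized $K3$ surface of genus $g$ with $\Pic(S)=\ZZ L\oplus\ZZ F$, where $F$ is an elliptic pencil and $L\cdot F=t\ge2$. If $g\ge1000\,t^3$, then $\irr_L(S)=t$. In particular, every integer between $2$ and $g^{1/3}/10$ is the polarized degree of irrationality of a $K3$ surface of genus $g$.
\end{thmIntr}

These surfaces have $\mu(S)\le2t$, hence $\irr(S)=O(\sqrt t)$. So the ratio $\irr_L(S)/\irr(S)$ takes arbitrarily large finite values.

Let us outline the proofs. Call a dominant rational map of surfaces \emph{indecomposable} if it has degree at least $2$ and the extension of function fields has no proper intermediate field. On the Galois closure of such a map we build divisors out of the ramification curves, bound their self-intersection from below, and apply the Hodge index theorem. The outcome is an upper bound for the degree of the branch curve, valid for any ramification and any primitive monodromy group.

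In higher Picard rank two further problems arise. The first is that the classes involved may be almost isotropic, as happens for maps close to preserving an elliptic fibration. We deal with this by a suitable choice of plane model of the target. The second is that a map to the plane may factor through other $K3$ surfaces, so we must control how $\mu$ changes under rational maps between $K3$ surfaces. For $\rho\ge4$ a local-global principle does this. It is not available for $\rho=2,3$, where we use the bound on the branch curve a second time.

The Hodge index theorem was applied to ramification curves on fibre products of covers of the plane by Kulikov \cite{Ku}. For triple covers by abelian surfaces, Martin \cite{Ma} used the residual correspondence, and Huang, Jiang and Yang \cite{HJY} used the Hodge index theorem on the Galois closure. Bounding $L^2$ through the sum of the multiplicities of the base points is an idea from \cite{EL}. Chern class constraints on the exceptional curves of a rational map between $K3$ surfaces appear in \cite{De,Ch}.

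\textbf{Structure of the paper.} Section~\ref{s1} contains the bound on the branch curve. We apply it to rational targets in Section~\ref{s2} and to $K3$ targets in Section~\ref{s3}. Theorem~\ref{main} and Corollary~\ref{rank} are proved in Section~\ref{s4}, and Theorem~\ref{exact} in Section~\ref{s5}. We work over $\mathbb C$, and use \cite{Hu} for standard facts on $K3$ surfaces.

\section{Bounding the branch curve via the Galois closure}\label{s1}

We first fix some language. A \emph{class} on a smooth projective surface $X$ is an element of $\NS(X')_\QQ$ for some smooth birational model $X'$, identified with its pullbacks to higher models. It is integral, or nef, if it is so on $X'$. The classes of non-negative square and non-negative degree on an ample class form the \emph{positive cone}. By the Hodge index theorem any two of them intersect non-negatively.

We put $K\cdot\xi=K_{X'}\cdot\xi$, for any model $X'$ carrying $\xi$. Every class can be written as $\xi=\bar\xi-\sum m_iE_i$, where $\bar\xi\in\NS(X)_\QQ$ and the $E_i$ are the total transforms of the exceptional curves of a sequence of blow-ups. Then
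\begin{equation}\label{bar}
\xi^2=\bar\xi^{\,2}-\sum m_i^2,\qquad K\cdot\xi=K_X\cdot\bar\xi+\sum m_i .
\end{equation}
If $\xi$ is nef, the $m_i$ are non-negative and do not increase along infinitely near points. For a curve $B\subset X$, we write $\deg_\xi B$ for the degree of $\xi$ on the strict transform of $B$.

Let $\varphi:X\dashrightarrow Y$ be dominant of degree $d$. Classes can be pulled back by $\varphi$. They can also be pushed forward: $\varphi_*\xi$ is the norm of $\xi$, taken on a model of $Y$ whose normalization in $\mathbb C(X)$ dominates a model carrying $\xi$. Both operations preserve integral classes and nef classes, and $\varphi_*\xi\cdot\eta=\xi\cdot\varphi^*\eta$; see \cite{BFJ}. For an irreducible curve $B\subset Y$, let $\sigma_B\le d$ be the number of sheets moved by the local monodromy around $B$. We call $B$ a \emph{branch curve} if $\sigma_B>0$.

\begin{lem}\label{hurwitz}
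Let $\varphi:X\dashrightarrow Y$ be dominant of degree $d$.
\begin{itemize}
\item[(i)] If $\xi=\bar\xi-\sum m_iE_i$ is a nef class on $Y$, then
$K\cdot\varphi^*\xi\le d\bigl(K\cdot\xi+\sum m_i\bigr)+\sum_B\sigma_B\deg_\xi B$.
\item[(ii)] If $X$ is a $K3$ surface and $L\in\NS(X)_\QQ$ is nef, then $K\cdot\varphi_*L\le0$. If $Y$ is a $K3$ surface too, then $\varphi_*L\in\NS(Y)_\QQ$.
\end{itemize}
\end{lem}

\begin{proof}
Represent $\varphi$ by a morphism $f:\tilde X\to\tilde Y$ between sufficiently high models, with ramification divisor $\tilde R=K_{\tilde X}-f^*K_{\tilde Y}$. We have $f_*\tilde R\le\sum\sigma_B\tilde B+d\sum E_i$, where $\tilde B$ is the strict transform of $B$. This gives (i). In (ii) we have $K\cdot\varphi_*L=f^*K_{\tilde Y}\cdot L=-\tilde R\cdot L\le0$. The last assertion follows from \eqref{bar}.
\end{proof}

\begin{setup}\label{setup}
Let $f:X\to Y$ be a generically finite morphism of degree $d$ between smooth projective surfaces. A \emph{ramification curve} is an irreducible curve $A\subset X$, not contracted by $f$, with ramification index $e_A\ge2$. We write
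\begin{itemize}
\item $R_0=\sum A$ for the reduced sum of the ramification curves;
\item $g_A$ for the genus of the normalization $\tilde A$ of $A$;
\item $m_z$, for $z\in\tilde A$, for the order at $z$ of the pullback of the maximal ideal of $f(z)$;
\item $\kappa_A=\sum_{z\in\tilde A}(m_z-1)$ for the number of zeros of the differential of $\tilde A\to Y$.
\end{itemize}
\end{setup}

A controlled number of blow-ups puts $f$ in normal form along the ramification curves.

\begin{lem}\label{normal}
There is a sequence of blow-ups $X'\to X$ on which the strict transforms $A'$ of the ramification curves are smooth and disjoint, and the following holds.
\begin{itemize}
\item[(i)] Every $q\in Y$ has local coordinates $(x,y)$ such that, at every point of every $A'$ over $q$, there are analytic coordinates $(u,w)$ with $A'=\{w=0\}$ and
\[
x=u^m,\qquad y=y_0(u)+u^aw^{e_A}\qquad(m\ge1,\ a\ge0).
\]
\item[(ii)] $-A'^2\le(2K_X+R_0)\cdot A+2(\kappa_A+2-2g_A)$.
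\end{itemize}
\end{lem}

\begin{proof}
Blow up singular points of the strict transform of $R_0$ until it is smooth. At each step $(2K+R_0)\cdot A$, computed with strict transforms, changes by $\mathrm{mult}(A)\,(2-\mathrm{mult}(R_0))\le0$. At the end it equals $2(2g_A-2)-A^2$.

Given $q$, choose $x$ general, so that it has order $m_z$ on $A$ at every point $z$ over $q$. Near $z$ we can write $A=\{w=0\}$ and $x=u^m+wh$, with $m=m_z$. If $m\ge2$, blow up $m$ times the point of the strict transform of $A$ over $z$. This replaces $w$ by $u^mw$, so $x$ becomes $u^m$ times a unit. In total $A^2$ drops by at most $2\kappa_A$, which proves (ii).

After changing $u$ we have $x=u^m$ in all cases. The Jacobian $mu^{m-1}\partial y/\partial w$ vanishes only along $A'$ and along curves contracted to $q$, and the latter lie in $\{u=0\}$. Hence $\partial y/\partial w$ is $u^aw^{e_A-1}$ times a unit. Integrating, and absorbing a unit in $w$, we get (i).
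\end{proof}

Write the ramification divisor of $X'\to Y$ as $\sum(e_A-1)A'+J$. In the coordinates above $J=(m-1+a)\dv(u)$. By adjunction,
\begin{equation}\label{jA}
j_A:=J\cdot A'=2g_A-2-f^*K_Y\cdot A-e_AA'^2\ \ge0 .
\end{equation}

Indecomposability will be used through the next lemma.

\begin{lem}\label{group}
Let $G$ be a primitive group of permutations of $\{1,\dots,d\}$. Suppose that $G$ acts orthogonally on a Euclidean space and permutes accordingly some vectors $v_1,\dots,v_d$ with $\sum v_i=0$. Let $\Sigma$ be the set of indices moved by an element $\tau\ne1$, and let $\bar v$ be the average of the $v_i$ with $i\in\Sigma$. Then $|\bar v|^2\le\frac12|v_1|^2$.
\end{lem}

\begin{proof}
Both sides are additive in orthogonal sums. So we may assume that the representation is irreducible, of dimension $n$, and that $|v_i|=1$. The $v_i$ are not all equal, so by primitivity they are distinct, and $\tau$ acts non-trivially. By Schur's lemma, $\sum_i\langle v_i,v\rangle^2=\frac dn|v|^2$ for all $v$.

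Taking $v=\bar v$ and using Cauchy--Schwarz gives $|\Sigma|\,|\bar v|^2\le d/n$. Now let $v$ be a unit vector orthogonal to all $\tau$-invariant vectors. These include $\bar v$ and the $v_i$ with $i\notin\Sigma$. Hence
\[
\frac dn=\sum_{i\in\Sigma}\langle v_i-\bar v,v\rangle^2\le|\Sigma|\,(1-|\bar v|^2).
\]
Together the two inequalities give $|\bar v|^2\le\frac12$.
\end{proof}

All our lower bounds rest on the following inequality.

\begin{prop}\label{key}
In Set-up~\ref{setup}, assume that $f$ is indecomposable and that $-K_Y$ is nef. Let $L\in\NS(X)_\QQ$ be nef, put $P=f_*L$, and assume $P^2>0$. Let $B$ run through any set of branch curves, and $A$ through the ramification curves above them. Then
\[
\sum_B\sigma_B\deg_PB\ \le\ 8d\sum_Ae_A\,L\cdot A\ +\ d\Bigl(8P^2\sum_A(j_A+1)\Bigr)^{1/2}.
\]
\end{prop}

\begin{proof}
Let $W$ be a smooth projective model of the Galois closure on which the Galois group $G$ acts, and on which the $d$ conjugate maps $p_1,\dots,p_d:W\to X'$ are morphisms. The group $G$ permutes them primitively. \emph{We divide all intersection numbers on $W$ by $\deg p_i=|G|/d$.}

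\smallskip\noindent\emph{The Hodge index inequality.}
Put $L_i=p_i^*L$ and $h=\frac1d\sum L_i$. The class $h$ is nef and is the pullback of $P/d$, so $h\cdot L_i=h^2=P^2/d$. The space $h^\perp$ is Euclidean for $|v|^2=-v^2/h^2$. The vectors $v_i=L_i-h$ lie in it, have sum zero, and satisfy $|v_i|\le1$. Set
\[
Q_{ik}=\tfrac12(L_i+L_k),\qquad q_{ik}=Q_{ik}^2/h^2=1-\tfrac14|v_i+v_k|^2\in[0,1].
\]
If $\Sigma$ is the set of indices moved by a non-trivial element of $G$, Lemma~\ref{group} gives
\begin{equation}\label{avg}
\frac1{|\Sigma|^2}\sum_{i,k\in\Sigma}q_{ik}=1-\tfrac12|v_1|^2-\tfrac12|\bar v|^2\ge\tfrac14 .
\end{equation}
Let $D$ be an effective $\QQ$-divisor with $-D^2\le\gamma$, where $\gamma\ge0$. We claim that
\begin{equation}\label{hodge}
q_{ik}\,D\cdot h\le2\,D\cdot Q_{ik}+\tfrac12(h^2\gamma)^{1/2}.
\end{equation}
Drop the indices; we may assume $q>0$. The class $qh-Q$ lies in the negative definite space $Q^\perp$ and has square $-q(1-q)h^2$. Applying Cauchy--Schwarz to it and to the projection of $D$ to $Q^\perp$, we get
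\[
(q\,D\cdot h-D\cdot Q)^2\le q(1-q)h^2\Bigl(\gamma+\frac{(D\cdot Q)^2}{qh^2}\Bigr)\le\tfrac14h^2\gamma+(D\cdot Q)^2 ,
\]
which implies \eqref{hodge}.

\smallskip\noindent\emph{The divisors.}
Fix a branch curve $B$. Put $A_B=\sum e_AA'$, summing over the ramification curves above $B$. Call an irreducible curve $\Gamma\subset W$ \emph{horizontal} if it dominates $B$. Its inertia group is cyclic, of an order $n_B$ independent of $\Gamma$, and a generator moves a set $\Sigma_\Gamma$ of $\sigma_B$ indices. The multiplicity of $\Gamma$ in $p_i^*A_B$ is $n_B$ if $i\in\Sigma_\Gamma$, and $0$ otherwise.

Take the coefficientwise minimum of $p_i^*A_B$ and $p_k^*A_B$, and discard its connected components that contain no horizontal curve. Call the result $D_B^{ik}$. Its horizontal part is the sum of the $n_B\Gamma$ with $i,k\in\Sigma_\Gamma$, and its other components are contracted by both $p_i$ and $p_k$. Since $h\cdot\sum_\Gamma n_B\Gamma=\deg_PB$, inequality \eqref{avg} gives
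\begin{equation}\label{low}
\sum_{i,k}q_{ik}\,D_B^{ik}\cdot h\ge\tfrac14\sigma_B^2\deg_PB .
\end{equation}
Moreover
\begin{equation}\label{push}
p_{i*}D_B^{ik}=\deg(p_i)\sum_Ac_A^{ik}A',\qquad\text{with }c_A^{ik}\ge0\text{ and }\sum_kc_A^{ik}=\sigma_Be_A .
\end{equation}

\smallskip\noindent\emph{Their self-intersection.}
Write $D=D_B^{ik}$ and $N=p_k^*J-p_i^*A_B+D$. We claim that $N\cdot D\ge0$.

Let $Z$ be a connected component of a fibre of $(p_i,p_k):W\to X'\times X'$, and suppose that $Z$ meets $D$. Then $Z$ is contained in the support of $D$. By the definition of $D$, it meets a horizontal component $\Gamma$ of $D$. Pull back the coordinates of Lemma~\ref{normal} by $p_i$ and by $p_k$, marking the latter with primes. On a small connected neighbourhood of $Z$ we have
\[
x=u^m=u'^{\,m'},\qquad y=y_0(u)+u^aw^e=y_0'(u')+u'^{\,a'}w'^{\,e'} .
\]
The map $(u,u')$ sends this neighbourhood into a single branch of the plane curve $u^m=u'^{\,m'}$, and it is not constant on $\Gamma$. The function $y_0(u)-y_0'(u')$ vanishes on $\Gamma$, because $w$ and $w'$ do. So it vanishes on that branch, and $u^aw^e=u'^{\,a'}w'^{\,e'}$ near $Z$. In other words, $p_i^*A_B-p_k^*A_B=(\frac{a'}{m'}-\frac am)\dv(x)$ there. Therefore, near $Z$,
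\[
p_i^*A_B-D=\max\Bigl\{0,\frac{a'}{m'}-\frac am\Bigr\}\dv(x),\qquad p_k^*J=\frac{m'-1+a'}{m'}\dv(x),
\]
and $N$ is a non-negative multiple of $\dv(x)$. It follows that $N$ has degree zero on the non-horizontal components of $D$. It also follows that $N$ is effective near the horizontal ones and contains none of them. The claim is proved.

As $-K_Y$ is nef, \eqref{jA} gives $-e_AA'^2\le j_A+2$. By the claim and \eqref{push},
\[
-(D_B^{ik})^2\le\gamma_B^{ik}:=\sum_A\bigl(c_A^{ik}(j_A+2)+c_A^{ki}j_A\bigr).
\]
Since $e_A\le\sigma_B$, we have $\sum_{i,k}\gamma_B^{ik}\le2d\sigma_B^2\sum_{A\to B}(j_A+1)$.

\smallskip\noindent\emph{Conclusion.}
For fixed $i,k$ the divisors $D_B^{ik}$ are pairwise disjoint. Apply \eqref{hodge} to $\sum_BD_B^{ik}/\sigma_B$, with $\gamma=\sum_B\gamma_B^{ik}/\sigma_B^2$, and sum over the $d^2$ pairs $(i,k)$. By \eqref{low}, \eqref{push} and Cauchy--Schwarz,
\[
\tfrac14\sum_B\sigma_B\deg_PB\le2d\sum_Ae_A\,L\cdot A+\frac d2\Bigl(\frac{P^2}d\cdot2d\sum_A(j_A+1)\Bigr)^{1/2}.\qedhere
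\]
\end{proof}

\section{Maps to rational surfaces}\label{s2}

From now on $S$ is a projective $K3$ surface and $H$ is the class of a line in $\PP^2$. We first bound the multiplicities of the base points of an indecomposable map.

\begin{prop}\label{plane}
Let $\varphi:S\dashrightarrow\PP^2$ be indecomposable of degree $d$. Let $L\in\NS(S)_\QQ$ be nef, put $P=\varphi_*L$, and assume $P^2>0$. Then
\[
K\cdot\varphi^*P+3d\,P\cdot H\le830\,d^2\,P\cdot H .
\]
\end{prop}

\begin{proof}
Call the left hand side $M$, and put $a=P\cdot H$ and $s=P^2$. Let $f:X\to\PP^2$ be a resolution of $\varphi$ which contracts no $(-1)$-curve, and write $H$ also for $f^*H$. The divisor $K_X$ is effective, so it is negative only on $(-1)$-curves. Hence the ramification divisor $R=K_X+3H$ is nef and big. With $b=R\cdot H$ we have $R^2=K_X^2+6b-9d\le6b$.

Let $A$ be a ramification curve. The Hurwitz formula for a general projection $\tilde A\to\PP^1$ gives $\kappa_A+2-2g_A\le2H\cdot A$. Also $2g_A-2\le(K_X+R_0)\cdot A$. So Lemma~\ref{normal}(ii) and \eqref{jA} yield
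\[
j_A+1\le(R+R_0)\cdot A+e_A(2R+R_0)\cdot A .
\]
Put $R_1=\sum(e_A-1)A$, so that $\sum e_AA=R_0+R_1$. Since $R$ is nef and $R-R_1$ is an effective contracted divisor, we have $R_0\cdot R_1\le R_0\cdot R\le R_1\cdot R\le R^2$. The Hodge index theorem then gives $R_0^2\le R^2$. Summing over all $A$,
\[
\sum(j_A+1)\le8R^2\le48b,\qquad\sum e_A\,L\cdot A\le2L\cdot R=6a .
\]
By Lemma~\ref{hurwitz}(ii) we have $K\cdot P\le0$, so the multiplicities of $P$ add up to at most $3a$. Lemma~\ref{hurwitz}(i) and Proposition~\ref{key} now give
\[
M\le6da+\sum\sigma_B\deg_PB\le54\,da+d\,(384\,sb)^{1/2}.
\]
The class $\frac{2a}sP-H$ has square $1$ and meets $P$ positively, so it lies in the positive cone. Intersecting its pullback with $R$, we find $sb\le2a\,R\cdot\varphi^*P\le2aM$. Thus
\[
M\le54\,da+d\,(768\,aM)^{1/2}\le54\,da+384\,d^2a+M/2,
\]
and the statement follows because $d\ge2$.
\end{proof}

We are still free to choose the plane model of the target. The next lemma is a variant of the classical reduction of linear systems by elementary transformations.

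\begin{lem}\label{cremona}
Let $P$ be an integral nef class on a rational surface $Y$, with $P^2>0$ and $K\cdot P\le0$. There are a birational map $Y\dashrightarrow\PP^2$, with line class $H$, and an integral class $I$ such that
\[
I^2=0,\qquad1\le I\cdot H\le4,\qquad(P\cdot I)(P\cdot H)\le6P^2 .
\]
\end{lem}

\begin{proof}
Consider the birational maps from $Y$ to Hirzebruch surfaces $\FF_n$, with fibre $F$ and minimal section $C$. Put $\beta=P\cdot F$ and $\alpha=P\cdot(C+\frac n2F)$. Then $\beta$ and $2\alpha$ are positive integers, and $\alpha\ge n\beta/2$. Choose a map minimizing first $\beta$ and then $\alpha$. Write $P=\bar P-\sum m_iE_i$ with $m_1\ge m_2\ge\cdots$, adding terms with $m_i=0$ if needed. Then
\[
P^2=2\alpha\beta-\sum m_i^2,\qquad\sum m_i\le2\alpha+2\beta .
\]
An elementary transformation at a point of multiplicity $m$ changes $2\alpha\beta$ by $(\beta-m)^2-m^2$. Hence $m_i\le\beta/2$ for all $i$.

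The curves of $|C+\max\{n,1\}F|$ through a suitable number of general points define a birational map to $\PP^2$. If $\alpha\ge\beta$, its line class satisfies $P\cdot H\le2\alpha$. We use this map in the first two cases below.

\emph{Case $\alpha\ge3\beta/2$.} Here $P^2\ge2\alpha\beta-\frac\beta2(2\alpha+2\beta)\ge\alpha\beta/3$, and we take $I=F$.

\emph{Case $\beta\le\alpha<3\beta/2$.} Here $n\le2$. Take $I=-K_{\FF_n}-E_1-\dots-E_8$, so that $I\cdot H\in\{3,4\}$. We have
\[
P\cdot I=2(\alpha-\beta)+\sum_{i\le8}\Bigl(\frac\beta2-m_i\Bigr)\ge\sum_{i>8}m_i ,
\]
and therefore
\[
P^2=2\beta(\alpha-\beta)+\sum_{i\le8}\Bigl(\frac{\beta^2}4-m_i^2\Bigr)-\sum_{i>8}m_i^2\ \ge\ \Bigl(\frac\beta2+m_8\Bigr)P\cdot I-m_8\,P\cdot I=\frac\beta2\,P\cdot I .
\]
This suffices, as $P\cdot H\le3\beta$.

\emph{Case $\alpha<\beta$.} Here $n\le1$, and $n=0$ would contradict the minimality of $\beta$. Contract $C$ to obtain the plane model, and write anew $P=aH-\sum m_iE_i$ with decreasing $m_i$. Then $a=\alpha+\beta/2<3\beta/2$. The pencil of lines through a point of multiplicity $m$ has degree $a-m\ge\beta$, so $m_i\le a/3$ for all $i$. Take $I=3H-E_1-\dots-E_9$. Then $P\cdot I=\sum_{i\le9}(\frac a3-m_i)\ge\sum_{i>9}m_i$, and the previous computation gives $P^2\ge\frac a3\,P\cdot I$.
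\end{proof}

\begin{thm}\label{rational}
If $S$ has an indecomposable map $\varphi$ of degree $d$ to a rational surface, then $\mu(S)\le(100\,d)^4$.
\end{thm}

\begin{proof}
Let $L$ be ample and $P=\varphi_*L$. Then $P^2\ge L^2>0$ and $K\cdot P\le0$, so we can choose $H$ and $I$ as in Lemma~\ref{cremona}. For a class $\xi$ on the target, write $\xi_S=\overline{\varphi^*\xi}\in\NS(S)_\QQ$. By \eqref{bar}, the map $\xi\mapsto\xi_S$ preserves positive cones. Since $P^2\le(P\cdot H)^2$, Proposition~\ref{plane} gives
\[
P_S^2\le dP^2+(K\cdot\varphi^*P)^2\le(830\,d^2\,P\cdot H)^2 .
\]
Put $\lambda=2(P\cdot I)/P^2$. The classes $I$ and $\lambda P-I$ have square zero and lie in the positive cone. So $I_S$ and $\lambda P_S-I_S$ lie in the positive cone of $S$, and
\[
0\le I_S^2\le\lambda^2P_S^2\le(12\cdot830\,d^2)^2\le(100\,d)^4 .
\]
If $I_S^2>0$ we are done. Otherwise $\varphi^*I=I_S$ by \eqref{bar}, so $I_S\cdot H_S=d\,I\cdot H$ lies between $1$ and $4d$. Then $0<(H_S+nI_S)^2\le8d$ for a suitable integer $n$.
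\end{proof}

\section{Maps between $K3$ surfaces}\label{s3}

In this section $\varphi:S\dashrightarrow S'$ is a dominant map of degree $d$ between projective $K3$ surfaces. Let $\pi:X\to S$ and $f:X\to S'$ resolve it, in such a way that $f$ contracts no $(-1)$-curve. Let $E_1,\dots,E_n$ be the total transforms of the exceptional curves of $\pi$.

The $2$-forms of $S$ and $S'$ pull back to proportional forms on $X$, so the ramification divisor of $f$ is $\sum E_i$. Its support $E$ is a disjoint union of trees of smooth rational curves. In particular $\varphi$ is \'etale outside a finite set, and its branch curves are rational.

Let $\phi=\pi_*f^*:H^2(S',\ZZ)\to H^2(S,\ZZ)$. If $x$ is orthogonal to all branch curves, then $f^*x=\pi^*\phi(x)$. For such $x$,
\begin{equation}\label{sim}
\phi(x)\cdot\phi(x')=d\,x\cdot x'\qquad\text{for all }x'.
\end{equation}
In particular, if $T$ and $T'$ are the transcendental lattices, $\phi$ embeds $T'(d)$ in $T$. The index is finite because the Hodge structure $T_\QQ$ is irreducible. Hence $S$ and $S'$ have the same Picard rank $\rho$.

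For most values of $\rho$ the embedding $T'(d)\subset T$ is all we need. We will use that an indefinite lattice of rank at least $4$ represents every non-zero integer that it represents over all $\ZZ_p$ \cite[Chapter~9, Theorem~1.5]{Ca}.

\begin{prop}\label{high}
If $\rho\ne2,3$, then $\mu(S)\le64\,d\,\mu(S')$.
\end{prop}

\begin{proof}
Put $y=d\,\mu(S')$. It is enough to show that $\NS(S)$ represents $64y$ over each $\ZZ_p$. For $\rho\ge4$ this is the result just quoted, and for $\rho=1$ it forces $\mu(S)$ to divide $64y$. Fix $p$, and take all lattices over $\ZZ_p$.

Let $U$ be the hyperbolic plane, $\Lambda\simeq U^{11}$ the $K3$ lattice, and $r=22-\rho$. Over $\ZZ$, the even lattices $\NS(S)\oplus U^r$ and $T(-1)\oplus\Lambda$ have the same signature and discriminant form. So they are isometric over $\ZZ_p$ \cite[Corollary~1.9.4]{Ni}, and likewise for $S'$. As $T'(d)$ embeds in $T$ and $\Lambda(d)$ embeds in $\Lambda$, we obtain an embedding
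\[
\langle y\rangle\oplus U(d)^r\subset\NS(S')(d)\oplus U(d)^r\hookrightarrow\NS(S)\oplus U^r .
\]
Let $G$ be the Gram matrix of the left hand side. Note that $yG^{-1}$ is integral.

By a Jordan splitting, $\NS(S)=N_1\oplus N_2$, where $8yN_1^\vee\subset N_1$ and the form on $N_2$ is divisible by $8py$. After projecting to $N_1\oplus U^r$, the Gram matrix becomes $G(1+8pZ)$, with $Z$ integral and self-adjoint for $G$. The binomial series gives a self-adjoint square root of $1+8pZ$, so the new matrix is congruent to $G$. By Witt cancellation there is $v\in N_1\otimes\QQ_p$ with $v^2=y$.

The vector $v/(2y)$ and all vectors of $N_1^\vee$ have square in $\mathfrak a=(8y)^{-1}\ZZ_p$. A lattice with this property lies in an $\mathfrak a$-maximal lattice, and any two $\mathfrak a$-maximal lattices of a quadratic space over $\QQ_p$ are isometric \cite[82:18 and 91:2]{OM}. Moving $v$ by an isometry, we may assume that $v/(2y)$ and $N_1^\vee$ lie in the same one. Then $(v/y)\cdot N_1^\vee\subset\mathfrak a$. Hence $8v\in N_1$, and $(8v)^2=64y$.
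\end{proof}

In Picard rank $2$ and $3$ we need geometry. The next estimate holds in any rank.

\begin{prop}\label{branch}
Suppose that $\varphi$ is indecomposable. Let $L$ be ample on $S$ and $P=\varphi_*L\in\NS(S')$. Then $(P\cdot B)^2\le384\,d^3P^2$ for every branch curve $B$.
\end{prop}

\begin{proof}
\emph{The number of blow-ups.}
Let $X\to\bar X\to S'$ be the Stein factorization of $f$. Let $\bar X_j\subset\bar X$ be the closed set where the local degree over $S'$ is at least $j$. The local degrees in a fibre add up to $d$, so $24d=\sum_{j\ge1}\chi_{\rm top}(\bar X_j)$.

The map $X\to\bar X$ collapses subtrees of $E$, and for $j\ge2$ the set $\bar X_j$ lies in the image of $E$. Hence $\chi_{\rm top}(\bar X_1)>0$, and for $j\ge2$ the number $\chi_{\rm top}(\bar X_j)$ is at least the number of curves in $\bar X_j$. This gives $\sum_A(e_A-1)\le24d$. Each $E_i$ contains a $(-1)$-curve of $X$. Such a curve $A$ is a ramification curve, and it has multiplicity $e_A-1$ in $\sum E_i$. Therefore $n\le24d$.

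\smallskip\noindent\emph{The number of cusps.}
Let $\mathcal F$ be the pullback by $f$ of the tangent bundle of $S'$, so that $\chi(\mathcal F)=4-24d$. The torsion-free sheaf $\pi_*\mathcal F$ agrees with the tangent bundle of $S$ outside a finite set, so $\chi(\pi_*\mathcal F)\le-20$. Thus $R^1\pi_*\mathcal F$ has length at most $24d-24$. For a ramification curve $A\simeq\PP^1$ it surjects onto $H^1(\mathcal F|_A)$. The saturation of the tangent bundle of $A$ in $\mathcal F|_A$ has a quotient of degree $-2-\kappa_A$, so $h^1(\mathcal F|_A)\ge\kappa_A+1$. Hence $\kappa_A+2\le24d$.

\smallskip\noindent\emph{Conclusion.}
We have $(2K_X+R_0)\cdot A=-4-A^2+A\cdot(R_0-A)\le2n$. By Lemma~\ref{normal}(ii) we get $-A'^2\le96d$, and \eqref{jA} gives $j_A+1\le96\,d\,e_A$. Apply Proposition~\ref{key} to the single curve $B$. Since $L\cdot A=0$ and $\sum_{A\to B}e_A\le\sigma_B$, we find $\sigma_B^2(P\cdot B)^2\le768\,d^3\sigma_BP^2$. Finally $\sigma_B\ge2$.
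\end{proof}

We need two more lemmas.

\begin{lem}\label{disc}
Let $\phi:\Lambda'\to\Lambda$ be a homomorphism between unimodular lattices of the same signature. Let $N'\subset\Lambda'$ be primitive and non-degenerate of rank $r$, and suppose that \eqref{sim} holds for all $x\in N'^\perp$. Then $N=\phi(N'^\perp)^\perp$ has the same signature as $N'$, and $\det N$ divides $d^r\det N'$.
\end{lem}

\begin{proof}
The statement on the signature is clear. Let $M'=N'^\perp$ and $M=N^\perp$. The adjoint $\phi^t$ is integral, and $\phi^t\phi=d$ on $M'$. So $\phi:M'\to M$ and $\phi^t:M\to M'$ are mutually adjoint, and $\phi\phi^t=d$ on $M$. It follows that multiplication by $d$ on $M^\vee/M$ factors through $M'^\vee/M'$, a group of order $|\det N'|$. Since $M^\vee/M\simeq N^\vee/N$ is generated by $r$ elements, we are done.
\end{proof}

\begin{lem}\label{pencil}
Suppose $\rho\le3$, and let $F'$ be an elliptic pencil on $S'$ orthogonal to all branch curves. Then $\varphi^*F'=\phi(F')$ is the class of an elliptic pencil on $S$.
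\end{lem}

\begin{proof}
The class $\varphi^*F'$ lies in $\NS(S)$ and is nef and isotropic. So it equals $aF$ for an elliptic pencil $F$, and $\varphi$ induces a map $\PP^1\to\PP^1$ of degree $a$ between the bases. As $\rho\le3$, the members of $|F'|$ have at most two components, so they are reduced. Their pullbacks to $S$ are reduced too, because $\varphi$ is \'etale outside a finite set. Hence the map of the bases is unramified, and $a=1$.
\end{proof}

\begin{prop}\label{lowrank}
There is an absolute constant $C_0$ such that, if $\rho\le3$ and $\varphi$ is indecomposable, then
\[
\mu(S)\le C_0\,d^4\qquad\text{or}\qquad\mu(S)\le4d\,\mu(S').
\]
\end{prop}

\begin{proof}
Let $N'\subset\NS(S')$ be the saturation of the span of the branch curves, and let $r\le3$ be its rank. There are three cases.

\smallskip\noindent\emph{$N'$ contains a class of positive square.}
Then $N'$ has signature $(1,r-1)$. With $P$ as in Proposition~\ref{branch}, the form $\|x\|^2=2(P\cdot x)^2/P^2-x^2$ is positive definite on $\NS(S')$, and $|x\cdot x'|\le\|x\|\,\|x'\|$. A branch curve has $B^2\ge-2$, so $\|B\|^2\le770\,d^3$. Choosing $r$ independent branch curves, we get $|\det N'|\le r!\,(770\,d^3)^r$.

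Lemma~\ref{disc} gives a lattice $N\subset H^2(S,\ZZ)$ of signature $(1,r-1)$ with $|\det N|\le r!\,(770\,d^4)^r$. It is orthogonal to $\phi(T')$, so it lies in $\NS(S)$. By a theorem of Blaney \cite{Bl}, an indefinite lattice of rank $r$ contains a vector $x$ with $0<x^2\le c_r|\det|^{1/r}$, where $c_r$ depends only on $r$. For a positive lattice of rank one this is trivial. Hence $\mu(S)\le C_0d^4$.

\smallskip\noindent\emph{$N'$ is negative definite or zero.}
We show that this cannot happen. The branch locus consists of at most two $(-2)$-curves, so its complement $\Omega\subset S'$ has $\chi_{\rm top}(\Omega)\ge20$. By purity, and since $f$ contracts no $(-1)$-curve, $f$ is finite \'etale over $\Omega$. Thus $\chi_{\rm top}(f^{-1}\Omega)\ge40$.

On the other hand, $f^{-1}\Omega$ is disjoint from $E$, so it is an open subset of $S$. Choose $x\in\NS(S')$ orthogonal to $N'$ with $x^2>0$. The curves of $S\setminus f^{-1}\Omega$ are orthogonal to $\phi(x)$, which has positive square. So $S\setminus f^{-1}\Omega$ consists of points and $ADE$ configurations, and $\chi_{\rm top}(f^{-1}\Omega)\le24$. This is a contradiction.

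\smallskip\noindent\emph{$N'$ is negative semidefinite and degenerate.}
Then some non-zero effective combination of branch curves lies in the radical of $N'$. It is nef and isotropic, hence a multiple of an elliptic pencil $F'$. By Lemma~\ref{pencil}, $F=\phi(F')$ is an elliptic pencil on $S$.

Write $H^2(S,\ZZ)=\langle F,G\rangle\oplus\Lambda_0$, with $G^2=0$ and $F\cdot G=1$. By \eqref{sim}, $\phi$ maps $F'^\perp$ to $F^\perp=\ZZ F\oplus\Lambda_0$. So $\Lambda_0'=F'^\perp\cap\phi^{-1}(\Lambda_0)$ is a complement to $\ZZ F'$ in $F'^\perp$. In particular it is unimodular, and we have a similar splitting $H^2(S',\ZZ)=\langle F',G'\rangle\oplus\Lambda_0'$.

We will construct a map $\psi:H^2(S',\QQ)\to H^2(S,\QQ)$ that multiplies the intersection form by $d$, agrees with $\phi$ on $T'$, and is such that $2\psi$ is integral. Then $2\psi$ maps $\NS(S')$ to $\NS(S)$, and $\mu(S)\le4d\,\mu(S')$ follows.

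Set $\psi(F')=F$ and $\psi(G')=dG$. If all members of $|F'|$ are irreducible, take $\psi=\phi$ on $\Lambda_0'$. Otherwise, as $\rho\le3$, the components of the fibres span a lattice $\langle F',\delta'\rangle$ with $\delta'\in\Lambda_0'$ and $\delta'^2=-2$. Let $M'$ be the orthogonal complement of $\delta'$ in $\Lambda_0'$. Let $\delta$ generate the orthogonal complement of $\phi(M')$ in $\Lambda_0$.

By Lemma~\ref{disc}, $\delta^2$ is negative and divides $2d$. Since $|\det\phi(M')|=2d^{19}$, the integer $-2d/\delta^2$ is a square, say $k^2$. Take $\psi=\phi$ on $M'$ and $\psi(\delta')=k\delta$. This has the required properties, because $T'\subset\ZZ F'\oplus M'$ and $2\Lambda_0'\subset M'\oplus\ZZ\delta'$.
\end{proof}

\section{The bounds for an arbitrary $K3$ surface}\label{s4}

A surface dominated by a $K3$ surface is regular and has Kodaira dimension at most $0$. So it is rational, or birational to a $K3$ or an Enriques surface. In the last case the map lifts to the $K3$ cover, since the complement of a finite set in a $K3$ surface is simply connected.

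\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Factor a map $S\dashrightarrow\PP^2$ of degree $d=\irr(S)$ into indecomposable maps, and stop at the first surface $Y$ which is not birational to a $K3$ surface:
\[
S=S_0\dashrightarrow S_1\dashrightarrow\cdots\dashrightarrow S_k\dashrightarrow Y .
\]
Let $d_i\ge2$ be the degree of the map starting at $S_i$, so that $d_0\cdots d_k\le d$. We have $\mu(S_k)\le(100\,d_k)^4$. Indeed, if $Y$ is rational this is Theorem~\ref{rational}. If $Y$ is an Enriques surface, then $S_k$ is its $K3$ cover and $\mu(S_k)\le4$.

If $\rho\ne2,3$, apply Proposition~\ref{high} to $S\dashrightarrow S_k$. We get $\mu(S)\le64\,(100\,d)^4\le(300\,d)^4$.

If $\rho\le3$, we may assume $C_0\ge100^4$. Let $j\le k$ be the first index with $\mu(S_j)\le C_0d_j^4$. For $i<j$, Proposition~\ref{lowrank} gives $\mu(S_i)\le4d_i\,\mu(S_{i+1})\le d_i^4\mu(S_{i+1})$. Hence $\mu(S)\le C_0d^4$.
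\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
Write $\mu=\mu(S)=2g-2$. Suppose first that $\Pic(S)=\ZZ L$. We recall the construction of \cite[Sections~1, 2 and~4]{Mo}. There is a stable rank $2$ bundle $\mathcal E$ with $c_1=L$, $c_2=\lceil g/2\rceil+1$ and $h^0\ge\lfloor g/2\rfloor+2$. Three independent sections of $\mathcal E$ vanishing to order $n_i$ at distinct points $z_i$ define a dominant map to $\PP^2$ of degree at most $c_2-\sum n_i^2$. Such sections exist as soon as $\sum n_i(n_i+1)\le\lfloor g/2\rfloor-1$.

Let $m$ be the largest even integer not exceeding $\lfloor g/2\rfloor-1$. Let $n_0$ be maximal with $n_0(n_0+1)\le m$,so that $n_0\le\frac12\mu^{1/2}$. The remainder is even and at most $2n_0$. By Gauss's theorem on sums of three triangular numbers, it has the form $\sum_{i=1}^3n_i(n_i+1)$. Then $n_1+n_2+n_3\le\sqrt{6n_0}$. As $c_2-m\le4$, we get
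\[
\irr_L(S)\le4+n_0+\sqrt{6n_0}\le\tfrac12\mu^{1/2}+2\mu^{1/4}+4 .
\]

For arbitrary $S$ we specialize as in \cite{CS}. The surface $S$ has a primitive quasi-polarization of degree $\mu$. Its ample model is the central fibre of a family over a curve $\Delta$ whose very general fibre has Picard rank one and genus $g$. After a base change, the total space has a rational map to $\PP^2\times\Delta$ over $\Delta$ whose degree satisfies the bound above. The valuation of the central fibre restricts to a divisorial valuation on $\PP^2\times\Delta$, and by Abhyankar's lemma the corresponding divisor is ruled. It is dominated by $S$, so it is rational. The degree of $S$ over it is at most the degree of the map of total spaces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rank}]
Let $\rho\le11$, and fix an even lattice $N$ of signature $(1,\rho-1)$. For every $n\ge1$ the lattice $N(n)$ embeds primitively in the $K3$ lattice \cite[Theorem~1.12.4]{Ni}. By the surjectivity of the period map it is the Picard lattice of a $K3$ surface $S$. Then $\mu(S)\ge n$, so $\irr(S)\ge c\,n^{1/4}$.

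Let $\rho\ge12$. The discriminant group of $\NS(S)$ is generated by $22-\rho\le\rho-2$ elements. So each $\NS(S)\otimes\ZZ_p$ has an even unimodular summand of rank at least $2$, and such a summand represents $2$. Hence $\mu(S)=2$, and $\irr(S)$ is bounded by Theorem~\ref{main}.
\end{proof}

\section{The polarized degree of irrationality of elliptic $K3$ surfaces}\label{s5}

In this last section we use Proposition~\ref{plane} with an isotropic class in place of an ample one.

\begin{proof}[Proof of Theorem~\ref{exact}]
\emph{A net of degree $t$.}
The lattice $\Pic(S)$ is not the hyperbolic plane, so $L$ is base point free. By Riemann--Roch, $L-F$ has a non-zero section $s_1$. For general $s_0\in H^0(L)$, the net $\mathbb Cs_0+s_1H^0(F)$ has no fixed component. It maps the members of $|F|$ to the lines through a point, with degree $t$. Thus $\irr_L(S)\le t$.

\smallskip\noindent\emph{No net of smaller degree.}
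Suppose that $\varphi=\varphi_V$ has degree $d<t$, and write $\varphi^*H=L-\sum m_iE_i$. The members of $|F|$ are irreducible and $V$ has no fixed component, so $m_i\le t$ for all $i$. By \eqref{bar},
\begin{equation}\label{genus}
2g-2\le d+t\,K\cdot\varphi^*H .
\end{equation}

Consider any factorization $\varphi=\varphi_2\circ\varphi_1$ through a surface $Y$, with degrees $d_1,d_2\ge1$. As $\rho=2$, we may take $Y$ to be rational or $K3$. The class $P_Y=\frac1t\varphi_{1*}F$ is nef and $P_Y\cdot\varphi_2^*H=1$. By the Hodge index theorem $d_2P_Y^2\le1$. If $P_Y^2=0$, then $F\cdot\varphi_1^*P_Y=0$, so $\varphi_1^*P_Y$ is proportional to $F$. Intersecting with $\varphi^*H$, we find in this case
\begin{equation}\label{prop}
\varphi_1^*P_Y=(d_1/t)\,F .
\end{equation}

Suppose that $Y$ is rational. Since $F\cdot\Pic(S)=t\ZZ$, the class $P_Y$ pairs integrally with every integral class, so it is integral by unimodularity. As $F$ is primitive and $d_1<t$, \eqref{prop} is impossible. Hence $P_Y^2=d_2=1$. Taking $Y=\PP^2$, we deduce in particular that $\frac1t\varphi_*F=H$.

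Now choose the factorization with $\varphi_2$ indecomposable. By the above, $Y$ is a $K3$ surface, and $P_Y\in\NS(Y)_\QQ$ by Lemma~\ref{hurwitz}(ii). Since $\varphi_{2*}P_Y=H$, Proposition~\ref{plane} gives $K\cdot\varphi_2^*H\le830\,d_2^2$.

It remains to control $\varphi_1$. As $F/t\in\NS(S)^\vee$, there is $\tau\in T_\QQ$ with $F/t+\tau\in H^2(S,\ZZ)$, and then $\tau^2\in\ZZ$. The push-forward of $F/t+\tau$ to $H^2(Y,\ZZ)$ has square $P_Y^2+d_1\tau^2$. So $P_Y^2$ is an integer, and it vanishes because $d_2\ge2$.

Thus $P_Y$ is proportional to an elliptic pencil $F'$ on $Y$. By \eqref{prop}, $F'$ is orthogonal to the branch curves of $\varphi_1$, and $\varphi_1^*F'=F$ by Lemma~\ref{pencil}. Hence $F'\cdot\varphi_2^*H=t/d_1$. The branch curves of $\varphi_1$ are rational, so they are among the singular members of $|F'|$. These are irreducible, and there are at most $24$ of them. Lemma~\ref{hurwitz}(i) gives
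\[
K\cdot\varphi^*H\le2d_1\,K\cdot\varphi_2^*H+24\,t\le1660\,d^2+24\,t .
\]
By \eqref{genus} we get $2g-2<1700\,t^3$, against the assumption $g\ge1000\,t^3$.

\smallskip\noindent\emph{Existence of the surfaces.}
The lattice with $L^2=2g-2$, $L\cdot F=t$ and $F^2=0$ is the Picard lattice of a $K3$ surface. Its only possible classes of square $-2$ are $\pm(L-\frac gtF)$, and $L-\frac gtF$ meets both $L$ and $F$ positively. So, up to sign and a reflection, $L$ is ample and $F$ is an elliptic pencil.
\end{proof}

\end{document}
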